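\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{H}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Herm}{\mathrm{Herm}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\title{Modularity of special cycles with $\ell$-adic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

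\begin{document}

\maketitle

{\it Abstract:} We prove the $\ell$-adic realization of Kudla's modularity
conjecture for special cycles with coefficients in algebraic local systems: their
classes in continuous \'etale cohomology are the Fourier coefficients of a
holomorphic vector-valued modular form. This holds for orthogonal and unitary
Shimura varieties over any totally real field, in all signatures, codimensions and
weights.

\section{Introduction}

Let $S$ be the Shimura variety of a quadratic space $V$ over a totally real field,
or of a Hermitian space $V$ over a CM field, and let $P$ be an equivariant
pluriharmonic polynomial on $V^g$ with values in an algebraic representation $W$.
The special cycle attached to $x\in V^g$ carries the section $P(x)$ of the
$\ell$-adic local system defined by $W$, and thus has a class in Jannsen's
continuous \'etale cohomology. We prove that the generating series of these classes
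converges and is a holomorphic Hilbert--Siegel, or Hermitian, modular form
(theorem \ref{main}). There is no condition on $g$, on $W$, on the number of
indefinite places or, in the unitary case, on the signatures. The variety need not
be compact, and we also treat the inner forms defined by division algebras. In
particular, the $\ell$-adic Abel--Jacobi images of these cycles are the
coefficients of a modular form (corollary \ref{AJ}). \par\vspace{2mm}

The question goes back to Gross, Kohnen and Zagier \cite{GKZ} for modular curves,
and to Kudla \cite{K1} in general; see the survey \cite{GT}, and \cite{Mad} for a
formulation over algebras with involution. In Betti cohomology, modularity is due
to Kudla and Millson \cite{KM2}, and to Funke and Millson \cite{FM} for orthogonal
groups with coefficients. For trivial coefficients it is known in Chow groups in
signature $(n,2)$ over $\QQ$ (\cite{Bo}, \cite{Zh}, \cite{BR}, and \cite{HM} on
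integral models), and for divisors over totally real fields (\cite{YZZ},
\cite{Li}). For several places of signature $(n,2)$ or $(n,1)$, Kudla \cite{K2} and
Maeda \cite{Ma1}, \cite{Ma2} deduce it from the Beilinson--Bloch conjecture. With
non-trivial coefficients, the results we know of beyond Betti cohomology concern
curves. The strongest is the recent theorem of Du \cite{Du}, following \cite{DP},
on Heegner cycles in the Chow groups of Kuga--Sato varieties. Our theorem gives the
$\ell$-adic realization of such a statement in every dimension and codimension. It
makes no assertion about Chow groups themselves. \par\vspace{2 mm}

The proof treats large weights first and deduces the others from them. If $V$ is
large and the highest weight of $W$ has as many non-zero entries as the genus
allows, the Betti cohomology vanishes in {\it all} degrees below that of the cycles
(\ref{vanishing}). Their continuous classes are then determined by their Betti
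classes, which are modular by Poisson summation (\ref{betti}). In general, we add
to $V$ a positive definite space $U$ and multiply $P$ by a determinant on $U^g$.
This moves the pair $(V,W)$ into the previous range, and multiplies the generating
series by a cuspidal theta series. It remains to divide by the latter
(\ref{division}). \par\vspace{2 mm}

Coefficients are needed in order to reach Galois representations with
non-consecutive Hodge--Tate weights, and it is in the cases of arithmetic interest
that the Betti classes vanish. But coefficients are also what makes the argument
work when $W$ is trivial. With constant coefficients, a large Shimura variety
always has cohomology in low even degrees, and in the unitary case it can have some
in odd degrees as well (compare \cite{K2}, remark 1.2). Some consequences and open
questions are collected in the last section. \par\vspace{2 mm}

The idea of enlarging $V$ and dividing by a theta series is that of Yuan, Zhang and
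Zhang \cite{YZZ}. It was combined with the results of Vogan and Zuckerman by Kudla
\cite{K2}, where the division is justified by an argument of Bruinier. The Schwartz
forms of \S\ref{secbetti} are those of Funke and Millson; we give a proof of their
theorem in the generality that we need. The new ingredient is the change of
coefficients in \S\ref{secmain}. \par\vspace{3 mm}

{\bf Notation}: $\ell$ is a prime. We identify $\Qb_\ell$ with $\CC$ by a fixed
field isomorphism, and view $\Qb$ inside $\CC$. $\AAA_f$ is the ring of finite
ad\`eles of $\QQ$. For a finite-dimensional $\QQ$-vector space $E$, we write
$E_\RR=E\otimes\RR$, and $\Sch(E)$ for the space of locally constant, compactly
supported, complex functions on $E\otimes\AAA_f$. If $E$ has a non-degenerate
symmetric form $\langle\,,\rangle$, Fourier transforms on $E_\RR$ and
$E\otimes\AAA_f$ are taken for the self-dual measures and for the character of
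$(\RR\times\AAA_f)/\QQ$ equal to $e^{2\pi it}$ on $\RR$. Poisson's formula then
reads
$\sum_{x\in E}\varphi(x)f(x)=\sum_{x\in E}\widehat\varphi(x)\widehat f(x)$.

\tableofcontents

\section{Continuous \'etale cohomology}

\subsection{Definitions} \label{cont} Varieties, morphisms, vector bundles and
$\ell$-adic sheaves are understood to be defined over a number field
$L\subset\Qb$, which we enlarge freely. If $X$ is smooth and quasi-projective and
$\FF$ is a lisse $\Qb_\ell$-sheaf on $X$, we put
$$\HH^i(X,\FF):=\varinjlim_L H^i_{\rm cont}(X_L,\FF),$$
where $H_{\rm cont}$ is the continuous \'etale cohomology of \cite{Ja}. These
$\CC$-vector spaces have pull-backs, cup products, Chern classes, and Gysin maps
for proper morphisms. By the existence of traces, the transition maps in the limit
are injective, and so is the pull-back to a finite \'etale covering. Nothing is
therefore lost by passing to the limit over $L$.

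Extending scalars to $\CC$, and trivializing Tate twists by the $e^{2\pi i/\ell^j}$,
gives the Betti realization
$$\cl:\HH^i(X,\FF)\longrightarrow H^i(X(\CC),\FF),$$
which is compatible with all these operations.

\begin{lemma}\label{inj} If $H^j(X(\CC),\FF)=0$ for all $j<i$, then $\cl$ is
injective on $\HH^i(X,\FF)$. \end{lemma}

{\it Proof:} In the Hochschild--Serre spectral sequence (\cite{Ja}, \S3)
$$H^a(L,H^j(X_{\Qb},\FF))\Rightarrow H^{a+j}_{\rm cont}(X_L,\FF),$$
the only term of total degree $i$ which can be non-zero is the one with $a=0$.
$\square$

\subsection{Excess intersection} \label{excess} Let $f':Z'\rightarrow X'$ be a
finite unramified morphism and $\iota:X\rightarrow X'$ any morphism, the three
varieties being smooth. Assume that $Z=X\times_{X'}Z'$ is smooth, and let
$f:Z\rightarrow X$ be the projection. The normal bundle of $f$ is a subbundle of
the pull-back of that of $f'$; let $\mathcal E$ be the quotient. For $\FF$ lisse on
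$X'$ and $w\in\HH^0(Z',f'^*\FF)$, we have
\begin{equation}\label{eqexcess}
\iota^*f'_*(w)=f_*\big(c_{\rm top}(\mathcal E)\cdot w_{|Z}\big).
\end{equation}
Indeed, the excess intersection formula (\cite{Fu}, theorem 6.3, and \cite{DJK},
\S\S3--4, for $\ell$-adic sheaves) says that the base change of the fundamental
class $\Qb_\ell\rightarrow f'^!\Qb_\ell(d)[2d]$, where $d$ is the codimension of
$f'$, is $c_{\rm top}(\mathcal E)$ times the fundamental class of $f$. The Gysin
maps with coefficients are obtained by tensoring these classes with $\FF$.

\section{Special cycles with coefficients}

\subsection{The Shimura varieties} \label{shimura} Let $B$ be a finite-dimensional
division algebra over $\QQ$ with a positive involution $*$, other than a totally
definite quaternion algebra. Then
$$B_\RR=\prod_{\sigma\in\Sigma}M_k(\KK),$$
the involution being the conjugate transpose, with $\KK=\RR$ (the {\it orthogonal
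case}) or $\KK=\CC$ (the {\it unitary case}). We put $\delta=[\KK:\RR]$. The main
examples have $k=1$: $B$ is then a totally real field or a CM field.

Let $V$ be a finite-dimensional right $B$-vector space with a non-degenerate
Hermitian form, so that $(xa,yb)=a^*(x,y)b$. We have $V_\RR=\bigoplus_\sigma
V_\sigma^k$, where $V_\sigma$ is a Hermitian space over $\KK$ of dimension
$m=k\dim_BV$, and the form is given on $V_\sigma^k$ by the Gram matrix. Let
$(p_\sigma,q_\sigma)$ be the signature of $V_\sigma$. In the orthogonal case we
assume that $q_\sigma\in\{0,2\}$. Let $G/\QQ$ be the identity component of the
unitary group of $V$. Thus $G(\RR)$ is $\prod SO(V_\sigma)$ or
$\prod U(V_\sigma)$.

Let $D=\prod D_\sigma$, where $D_\sigma$ is the space of maximal negative definite
subspaces $z_\sigma\subset V_\sigma$. We assume that $\dim D>0$. In the unitary
case, $D_\sigma$ is open in a complex Grassmannian. In the orthogonal case, if
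$q_\sigma=2$, a continuous choice of an isotropic line in $z_\sigma\otimes\CC$
makes $D_\sigma$ an open subset of a quadric. In both cases we write $\TT_\sigma$
for the tautological holomorphic bundle, of rank $\delta q_\sigma/2$. We put
$$\NN:=\bigoplus_\sigma(\TT_\sigma^\vee)^k,\qquad b:={\rm rank}\,\NN.$$
Pairing with $v\in V_\RR$ defines a holomorphic section $s_v$ of $\NN$. For
$z\in D$, the map $v\mapsto s_v(z)$ factors through the orthogonal projection to
$\bigoplus z_\sigma^k$, and identifies this space with $\NN_z$ as a real vector
space.

$D$ is a component of the usual Shimura datum for $G$, in which the Hodge
cocharacter at $z$ acts trivially on the orthogonal complement of $z$. Fix a neat
compact open subgroup $K\subset G(\AAA_f)$, and put
$$\Gamma=K\cap G(\QQ)\cap G(\RR)^0,\qquad S=\Gamma\backslash D.$$
Every component of the Shimura variety is of this form, for a conjugate of $K$. The
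theory of canonical models (\cite{De}, \cite{Mi}) gives $S$ and the automorphic
bundle $\NN$ models over a number field. As the centre of $G$ is compact at
infinity, the tower of Shimura varieties is a $K$-torsor over the variety of level
$K$. Each algebraic representation $W$ of $G_\CC=G_{\Qb_\ell}$ therefore defines a
lisse sheaf on $S$, again denoted by $W$. We put
$$e:=c_b(\NN)\in\HH^{2b}(S,\Qb_\ell(b)).$$

\subsection{The cycles} \label{cycles} Fix $g\geq1$, and put
$$n:=gk,\qquad c:=gb,\qquad \VV:=V_\RR^g=\bigoplus_\sigma V_\sigma^n .$$
For $x\in\VV$, let $s_x=(s_{x_1},\dots,s_{x_g})$, a section of $\NN^g$. For
$x\in V^g$, let $T(x)=\frac12((x_i,x_j))$; it lies in the $\QQ$-vector space
$\Herm$ of Hermitian matrices in $M_g(B)$. Let $r(x)$ be the dimension of the
$B$-span of the $x_i$, and let $G_x$, $\Gamma_x$ be the stabilizers of $x$.

The zero locus $D_x$ of $s_x$ is non-empty exactly when the span of the $x_i$ is
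positive definite at all $\sigma$. We then say that $x$ is {\it positive}; this
includes $x=0$. In that case, after multiplying $x$ by an element of $GL_g(B)$, we
have $s_x=(s',0)$, where $s'$ is a section of $\NN^{r(x)}$ which vanishes
transversally. So $D_x$ is smooth as an analytic space, with normal bundle
$\NN^{r(x)}$. The map
$$f_x:Z_x:=\Gamma_x\backslash D_x\longrightarrow S$$
is finite and unramified.

Canonical models and automorphic bundles are functorial for the inclusion
$G_x\subset G$ (\cite{De}, \S5, \cite{Mi}, ch.~III; if $D_x$ is a point, use a
maximal $\QQ$-torus of $G_x$ instead). Hence $f_x$ and the description of its
normal bundle are defined over a number field, and $f_x^*W$ is the sheaf attached
to the restriction of $W$. In particular, a vector $w\in W$ fixed by $G_x$ defines
an element of $\HH^0(Z_x,f_x^*W)$.

Let $P:\VV\rightarrow W$ be a $G(\RR)$-equivariant map which is polynomial on the
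real vector space $\VV$, and let $\varphi\in\Sch(V^g)$ be fixed by $K$. For
$T\in\Herm$, the positive $x$ with $T(x)=T$ and $\varphi(x)\neq0$ form finitely
many $\Gamma$-orbits, by reduction theory. We define
$$Z(T;\varphi,P):=\sum_{\substack{x\in\Gamma\backslash V^g\ {\rm positive}\\
T(x)=T}}\varphi(x)\;e^{g-r(x)}\cdot f_{x*}\big(P(x)\big)\ \in\ \HH^{2c}(S,W(c)).$$
This class vanishes unless $T$ is positive semi-definite and lies in a lattice
depending only on $\varphi$. For $P=1$ it is the class of Kudla's weighted cycle
(\cite{K1}, \cite{K2}).

\subsection{Generating series} \label{series} The group
$M=GL_g(B_\RR)=\prod_\sigma GL_n(\KK)$ acts on $\VV$ on the right, and we put
$P^a(x)=P(xa)$ for $a\in M$. The symmetric form
$$\langle x,x'\rangle:=\sum_\sigma{\rm Re}\ \tr\,(x,x')_\sigma$$
on $\VV$ is rational on $V^g$, and the adjoint of $a\in M$ is $a^*$. Let $\Delta$
be its Laplacian. A polynomial $P$ is {\it pluriharmonic} if $\Delta P^a=0$ for all
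$a\in M$.

Let $\hh\subset\Herm\otimes_\QQ\CC$ be the tube domain over the cone of positive
definite elements $y\in\Herm_\RR$. It is a product of Siegel, or Hermitian,
half-spaces of degree $n$. We put
$$q^T=\exp\Big(2\pi i\sum_\sigma\tr(T_\sigma\tau_\sigma)\Big)\quad(\tau\in\hh),
\qquad N_V(y)=\prod_\sigma\det(y_\sigma)^{\delta m/2}.$$
Note that $N_V(y)$ is the determinant of $y^{1/2}$ acting on $\VV$. For a linear
form $\eta$ on $\HH^{2c}(S,W(c))$, consider the formal series
$$\Phi_\eta(\tau;\varphi,P):=\sum_{T\in\Herm}\eta\big(Z(T;\varphi,P)\big)\,q^T.$$

{\bf Definition:} The form $\eta$ is {\it modular} if, for every $\varphi$ as above
and every equivariant pluriharmonic $P:\VV\rightarrow W$ which is homogeneous, say
of degree $\kappa$, the series $\Phi_\eta(\tau;\varphi,P)$ converges absolutely on
$\hh$ and satisfies
\begin{equation}\label{inversion}
\Phi_\eta(iy^{-1};\varphi,P)=(-1)^c\,i^\kappa\,N_V(y)\;
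\Phi_\eta(iy;\widehat\varphi,P^y)\qquad\text{for all }y>0.
\end{equation}

{\it Remark:} This is modularity in the usual sense. Since $i^\kappa P^y$ is a
polynomial in $iy$, the identity (\ref{inversion}) extends analytically to a
formula for $\tau\mapsto-\tau^{-1}$. For $\beta\in\Herm$ and $a\in GL_g(B)$, the
definitions give directly
$$\Phi_\eta(\tau+\beta;\varphi,P)=\Phi_\eta(\tau;\varphi_\beta,P),\qquad
\Phi_\eta(a\tau a^*;\varphi^a,P^a)=\Phi_\eta(\tau;\varphi,P),$$
where $\varphi_\beta(x)=\varphi(x)\exp(2\pi i\sum_\sigma\tr(T(x)\beta)_\sigma)$ on
$V^g$, and $\varphi^a(x)=\varphi(xa)$. These three kinds of transformations
generate the rational points of the group of the split skew-Hermitian form on
$B^{2g}$, which is $Sp_{2g}$ or $U(g,g)$ when $k=1$. The three formulas are the
laws of a theta series with pluriharmonic coefficients, $\varphi$ being transformed
by the Weil representation. Thus, if $R$ is the span of the $P^a$, the function
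$\tau\mapsto\Phi_\eta(\tau;\varphi,\cdot)\in R^\vee$ is a holomorphic modular form
for a congruence subgroup depending only on $V$ and $\varphi$. Its weight is
$\det^{\delta m/2}$ twisted by $R^\vee$.

\subsection{Restriction to a subspace} \label{setres} Let $U=B^t$, $t\geq0$, with
its standard positive definite form, and let $V'=V\oplus U$. Objects attached to
$V'$ carry a prime. The integers $q_\sigma$, $b$ and $c$ are the same for $V$ and
$V'$. We embed $G$ in $G'$ by letting it act trivially on $U$. If $K'$ is neat and
contains $K$, the inclusion $D\subset D'$ induces a morphism
$\iota:S\rightarrow S'$. We have $\iota^*\NN'=\NN$, and $\iota^*W'$ is the sheaf
attached to the restriction of $W'$ to $G$. The next formula is well known for
trivial coefficients (\cite{YZZ}, \cite{K2}).

\begin{prop}\label{restriction} Let $\varphi_U\in\Sch(U^g)$, assume that $K'$
fixes $\varphi\otimes\varphi_U$, and let $P':\VV'\rightarrow W'$ be an equivariant
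polynomial. Then
$$\iota^*Z'(T;\varphi\otimes\varphi_U,P')=\sum_{u\in U^g}\varphi_U(u)\,
Z\big(T-T(u);\varphi,P'(\cdot,u)\big).$$
\end{prop}

{\it Proof:} Let $\mathcal X$ be the set of $x'=(x,u)\in V'^g$ such that $T(x')=T$
and $\varphi(x)\varphi_U(u)\neq0$. The disjoint union of the cycles occurring on
the left is $Z'=\Gamma'\backslash\coprod_{x'\in\mathcal X}D'_{x'}$. Since $\Gamma'$
acts freely on $D'$,
$$S\times_{S'}Z'=\Gamma\backslash\coprod_{x'\in\mathcal X}(D\cap D'_{x'}).$$
The restriction of $s_{x'}$ to $D$ is $s_x$, so $D\cap D'_{x'}=D_x$ as analytic
spaces. The fibre product is therefore smooth. It is the disjoint union of the
$Z_x$, indexed by the pairs $(x,u)\in\mathcal X$ with $x$ positive and taken modulo
$\Gamma$. On such a component, the excess bundle is a quotient of $\NN^{r(x')}$ by
$\NN^{r(x)}$, so its top Chern class is $e^{r(x')-r(x)}$. By (\ref{eqexcess}), this
component contributes
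$$\varphi(x)\varphi_U(u)\;e^{g-r(x')}\,e^{r(x')-r(x)}\cdot f_{x*}\big(P'(x,u)\big).$$
We conclude by summing, as $T(x')=T(x)+T(u)$. $\square$ \par\vspace{2 mm}

For $U=0$, this says that the classes $Z(T;\varphi,P)$ are compatible with a change
of level.

\section{Preliminaries on vanishing and convergence}

\subsection{Full representations} \label{full} Assume that $m>2n$. An irreducible
representation of $G_\CC$ is a tensor product of representations $W_\sigma$ of
$SO_m$, or of $GL_m$. We call it {\it full} if, for every $\sigma$, the highest
weight of $W_\sigma$ has exactly $\delta n$ non-zero entries in the standard
coordinates. A representation is full if its irreducible constituents are. The dual
of a full representation is full.

We shall use the following theorem of Kashiwara and Vergne \cite{KV}. For a
partition $\lambda$ with at most $n$ parts, let $\rho_\lambda$ be the corresponding
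polynomial representation of $GL_n$. As a representation of $G_\CC\times M$, the
space of complex pluriharmonic polynomials on $\VV$ is the tensor product over
$\sigma$ of the spaces
\begin{equation}\label{KV}
\bigoplus_\lambda W_\lambda^\vee\otimes\rho_\lambda\quad(\KK=\RR),\qquad\qquad
\bigoplus_{\lambda,\nu}W_{\lambda,\nu}^\vee\otimes\rho_\lambda\otimes
\overline{\rho_\nu}\quad(\KK=\CC).
\end{equation}
Here $W_\lambda$ has highest weight $(\lambda_1,\dots,\lambda_n,0,\dots,0)$, and
$W_{\lambda,\nu}$ has highest weight
$(\lambda_1,\dots,\lambda_n,0,\dots,0,-\nu_n,\dots,-\nu_1)$.

Bounds of the following kind are familiar consequences of \cite{VZ}; compare
\cite{FM}.

\begin{prop}\label{vanishing} Assume that $p_\sigma\geq4c+3$ for all $\sigma$, and
that $W$ is full. Then $H^j(S(\CC),W)=0$ for all $j<2c$. \end{prop}

{\it Proof:} Note that $c\geq n$, and that $2c=\sum_\sigma\delta nq_\sigma$. We may
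assume $W$ irreducible. Let $\mathcal G=\prod\mathcal G_\sigma$ be the identity
component of the real points of the derived group of $G$. It contains $\Gamma$.
Indeed, in the unitary case the reduced norm of an element of $\Gamma$ is an
algebraic integer whose conjugates all have absolute value $1$, hence a root of
unity, hence $1$ by neatness. We first claim that, for $j<2c$,
\begin{equation}\label{matsushima}
H^j(S(\CC),W)=\bigoplus_\pi H^j(\mathfrak g,K_\infty;\pi\otimes W),
\end{equation}
where $\pi$ runs, with multiplicity, through the discrete spectrum of
$L^2(\Gamma\backslash\mathcal G)$.

If $S$ is compact, this is Matsushima's formula (\cite{BW}, ch.~VII). Otherwise $V$
is isotropic and $\mathcal G$ has no compact factor. The right-hand side is then
the $L^2$-cohomology of $S$ (\cite{BC}), which is the intersection cohomology of
the Baily--Borel compactification (\cite{Lo}, \cite{SS}). The latter agrees with
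the cohomology of $S$ in degrees less than the complex codimension of the boundary.
A proper boundary component of $D_\sigma$ has dimension at most $1$ in the
orthogonal case, where $\dim D_\sigma=m-2$. It has dimension at most
$(p_\sigma-1)(q_\sigma-1)$ in the unitary case, where
$\dim D_\sigma=p_\sigma q_\sigma$. So this codimension is at least $m-3\geq2c$,
which proves (\ref{matsushima}).

By the K\"unneth formula, it is now enough to prove the following for each $\sigma$
with $q_\sigma>0$: if $\pi_\sigma$ is an irreducible unitary representation of
$\mathcal G_\sigma$ and
$H^j(\mathfrak g_\sigma,K_\sigma;\pi_\sigma\otimes W_\sigma)\neq0$, then
$j\geq\delta nq_\sigma$.

Fix a compact Cartan subgroup, and write
$\mathfrak g_\sigma=\mathfrak k\oplus\mathfrak p$. By \cite{VZ}, theorems 5.5 and
5.6, there are a $\theta$-stable parabolic subalgebra
$\mathfrak l\oplus\mathfrak u$ and an extremal weight $\mu$ of $W_\sigma^\vee$ such
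that $\mu$ is orthogonal to the roots of $\mathfrak l$ and
$j\geq\dim(\mathfrak u\cap\mathfrak p)$. Hence $j$ is at least the number $J$ of
pairs $\pm\alpha$ of non-compact roots which are not orthogonal to $\mu$. The
weight $\mu$ has exactly $\delta n$ non-zero entries.

In the orthogonal case, write $\mu=(\mu_0;\mu_1,\dots,\mu_s)$ with
$s=\lfloor p_\sigma/2\rfloor\geq 2n$. The roots
$\pm\varepsilon_0\pm\varepsilon_i$ are non-compact. If $\mu_0=0$, each of the $n$
non-zero $\mu_i$ gives two pairs, so $J\geq2n$. If $\mu_0\neq0$, one of
$\mu_0\pm\mu_i$ is non-zero for each $i$, so $J\geq s\geq2n$.

In the unitary case, write
$\mu=(\mu_1,\dots,\mu_{p_\sigma};\mu'_1,\dots,\mu'_{q_\sigma})$. Then $J$ is the
number of pairs $(i,i')$ with $\mu_i\neq\mu'_{i'}$. If all the $\mu'_{i'}$ vanish,
$J=2nq_\sigma$. If one of them does not, we compare it with the $\mu_i$ which
vanish, and get $J\geq p_\sigma-2n\geq2c\geq2nq_\sigma$. $\square$

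\subsection{Division of Fourier series} By a {\it formal series} we mean a series
$\sum a(T)q^T$ with complex coefficients, supported on the positive semi-definite
elements of some lattice in $\Herm$. Only finitely many of these elements have
$\mathfrak t(T):=\sum_\sigma\tr\,T_\sigma$ below a given bound, so formal series
can be multiplied. We say that one {\it converges} if it converges absolutely on
$\hh$.

\begin{lemma}\label{division} Let $\Phi$ be a formal series, and let
$(\theta_\alpha)$ be a family of convergent formal series with no common zero in
$\hh$. If all the products $F_\alpha=\theta_\alpha\Phi$ converge, then $\Phi$
converges. \end{lemma}

{\it Proof:} We have $F_\alpha\theta_\beta=F_\beta\theta_\alpha$ formally, hence as
functions. So the quotients $F_\alpha/\theta_\alpha$ glue to a holomorphic function
$f$ on $\hh$. Fix $\alpha$ with $\theta:=\theta_\alpha\neq0$, put $F=F_\alpha$, and
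let $\Lambda\subset\Herm$ be a lattice containing the supports of $\theta$ and
$\Phi$. Then $f$ is periodic under the dual lattice. It therefore has an absolutely
convergent expansion $\sum_{T\in\Lambda}a'(T)q^T$, in which $T$ is not yet known to
be semi-definite. We show that this expansion is $\Phi$.

Choose an integer $d\geq1$ with $d\,\mathfrak t(\Lambda)\subset\ZZ$. For each of
our series, let an index $j$ denote the part where $d\,\mathfrak t(T)=j$. The
$\theta_j$, $\Phi_j$ and $F_j$ are finite sums, and vanish for $j<0$. Fix $\tau$
with $\theta(\tau)\neq0$. Let $w=e^{2\pi i\zeta/d}$ with ${\rm Im}\,\zeta>0$, and
evaluate $\theta f=F$ at $\tau+\zeta\cdot1$. This gives
$$\Big(\sum_{j\geq0}\theta_j(\tau)w^j\Big)\Big(\sum_{j\in\ZZ}f_j(\tau)w^j\Big)
=\sum_{j\geq0}F_j(\tau)w^j\qquad(0<|w|<1).$$
The first factor is not identically zero. The second is thus meromorphic at $w=0$,
and its Laurent series is the quotient of the two others in $\CC((w))$. This
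quotient is $\sum_j\Phi_j(\tau)w^j$, since $\theta\Phi=F$ formally. So $f_j=\Phi_j$
on a dense open subset of $\hh$, for every $j$. We conclude by the uniqueness of
Fourier coefficients. $\square$

\section{Modularity in Betti cohomology}\label{secbetti}

\subsection{Review of the Kudla--Millson form} \label{KM} A point $z\in D$ defines
a maximal negative subspace $\bigoplus z_\sigma^n$ of the real quadratic space
$\VV$, of dimension $2c$. We identify it with $\NN_z^g$ as in \S\ref{shimura}. This
gives $\NN^g$ a Euclidean metric, for which
$$|x|_z^2:=\langle x,x\rangle+2|s_x(z)|^2$$
is positive definite on $\VV$. We orient $\NN^g$ by its complex structure. By a
{\it Thom form} we mean a closed $G(\RR)^0$-invariant form of degree $2c$ on the
total space of $\NN^g$, which decreases rapidly along the fibres with all its
derivatives, and has integral $1$ on each fibre.

For $v\in\VV$, consider the operator
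$\mathcal D_v=\frac12\langle x,v\rangle-\frac1{4\pi}\partial_v$ on functions of
$x\in\VV$. These operators commute with each other, and
\begin{equation}\label{creation}
\widehat{\mathcal D_vf}=i\,\mathcal D_v\widehat f,\qquad
\mathcal D_v\big(e^{-\pi\langle x,x\rangle}f\big)=e^{-\pi\langle x,x\rangle}
\Big(\langle x,v\rangle-\frac1{4\pi}\partial_v\Big)f .
\end{equation}

Kudla and Millson \cite{KM1} attach to the real quadratic space $\VV$ a Schwartz
function with values in the $2c$-forms on the Grassmannian of its maximal negative
subspaces. Let $\psi(x)$ be its pull-back to $D$. We need two facts about it.

i) By its definition, each component of $\psi$ at $z$ is obtained from the Gaussian
$e^{-\pi|x|_z^2}$ by applying a homogeneous polynomial of degree $2c$ in the
$\mathcal D_v$. The Gaussian is its own Fourier transform, so (\ref{creation})
gives $\widehat\psi=(-1)^c\psi$.

ii) After multiplying $\psi$ by a non-zero constant, we have
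$$\psi(x)=e^{-\pi\langle x,x\rangle}\,s_x^*\UU,$$
where $\UU$ is the Thom form of Mathai and Quillen \cite{MQ}. Along the fibres,
$\UU$ is a polynomial times $e^{-2\pi|\cdot|^2}$. This is the main theorem of
Branchereau \cite{Br}, which extends a result of Garcia \cite{Ga}.

\begin{lemma}\label{thom} Let $\UU_0$ be any Thom form, and let $T\in\Herm$. The
series
$$\sum_{x\in V^g,\ T(x)=T}\varphi(x)\,P(x)\,s_x^*\UU_0$$
converges to a closed $W$-valued form on $S$, whose class is
$\cl\,Z(T;\varphi,P)$. \end{lemma}

{\it Proof:} Let $\mathcal X$ be the set of $x\in V^g$ with $T(x)=T$ and
$\varphi(x)\neq0$. It lies in a lattice, and $|x|_z^2-2|s_x(z)|^2$ is constant on
it. So the series, and the same series for any rapidly decreasing invariant form in
place of $\UU_0$, converges locally uniformly on $D$ with all its derivatives.

We first reduce to compact support. Let $h(v,\epsilon)=v/\sqrt{1-\epsilon|v|^2}$,
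defined on the open subset $\epsilon|v|^2<1$ of $\NN^g\times[0,1]$. We have
$|h|\geq|v|$ and $(1-\epsilon|v|^2)^{-1}=1+\epsilon|h|^2$, so the derivatives of
$h$ are bounded by polynomials in $|h|$. Hence $h^*\UU_0$, extended by zero, is
smooth, closed and rapidly decreasing. Its restriction to $\epsilon=1$ is a Thom
form $\UU_1$ supported in $|v|\leq1$. Integration over $\epsilon$ shows that
$\UU_1-\UU_0$ is the differential of a rapidly decreasing invariant form. We may
thus replace $\UU_0$ by $\UU_1$.

Let $Y=\Gamma\backslash(\mathcal X\times D)$, a covering space of $S$. The $s_x$
define a section $s$ of $\NN^g$ on $Y$, and the $\varphi(x)P(x)$ a flat section $w$
of $W$. The closed set $\{|s|\leq1\}$ is proper over $S$, and our form is the sum
of $w\,s^*\UU_1$ over the sheets. Its class is therefore the image in
$H^{2c}(S(\CC),W)$ of
$$w\cdot s^*(\text{Thom class of }\NN^g)\ \in\ H^{2c}_{s^{-1}(0)}(Y,W).$$
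Now $s^{-1}(0)$ is the disjoint union of the $Z_x$, for the positive
$x\in\Gamma\backslash\mathcal X$. On the component $\Gamma_x\backslash D$ of $Y$,
an automorphism of the complex bundle $\NN^g$ turns $s$ into $(s',0)$, with $s'$ a
transversal holomorphic section of $\NN^{r(x)}$ (\S\ref{cycles}). The pull-back of
the Thom class is then the class of $Z_x$ times the Euler class of $\NN^{g-r(x)}$,
as required. $\square$

\begin{prop}\label{betti} Every linear form on $\HH^{2c}(S,W(c))$ which factors
through $\cl$ is modular. \end{prop}

{\it Proof:} Let $P$ be equivariant, pluriharmonic and homogeneous of degree
$\kappa$. Substituting $\mathcal D_v$ for each linear form $\langle\cdot,v\rangle$
in $P$ gives an operator $P(\mathcal D)$. Following \cite{FM}, we put
$\psi_P=P(\mathcal D)\psi$. This is a Schwartz function on $\VV$, equivariant under
$G(\RR)^0$, with values in the closed $W$-valued forms on $D$. By (\ref{creation}),
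\begin{equation}\label{fourier}
\widehat{\psi_P}=(-1)^c\,i^\kappa\,\psi_P .
\end{equation}

Put $\omega(x)=s_x^*\UU$. Let $E=\sum_j\partial_{v_j}\otimes\partial_{v_j^*}$,
where $(v_j)$ and $(v_j^*)$ are dual bases of $\VV$; it acts on functions of
$(x,x')\in\VV\times\VV$. We have the identity of formal series in $v$
$$\exp\Big(\langle x,v\rangle-\frac{\partial_v}{4\pi}\Big)=
e^{-\langle v,v\rangle/8\pi}\,e^{\langle x,v\rangle}\,e^{-\partial_v/4\pi}.$$
Together with (\ref{creation}), it shows that
$$\psi_P(x)=e^{-\pi\langle x,x\rangle}\,
\Big[e^{-E/4\pi}\big(e^{-\Delta/8\pi}P\otimes\omega\big)\Big](x,x),$$
and here $e^{-\Delta/8\pi}P=P$. As $\UU$ is closed, Cartan's formula gives
$\partial_v\omega=d\gamma_v$, where $\gamma_v(x)$ is the pull-back by $s_x$ of the
contraction of $\UU$ with the vertical vector field $s_v$. Thus
$E(P\otimes\omega)=d\big(\sum_j\partial_{v_j}P\otimes\gamma_{v_j^*}\big)$. Since
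$E$ commutes with $d$, we obtain
\begin{equation}\label{exact}
\psi_P(x)=e^{-\pi\langle x,x\rangle}\,P(x)\,s_x^*\UU+d\xi_P(x),
\end{equation}
where $\xi_P$ is equivariant under $G(\RR)^0$ and is a polynomial in $x$ times
$e^{-\pi|x|_z^2}$.

Let $y>0$ and $a=y^{1/2}$. The polynomial $P^{a^{-1}}$ has the same properties as
$P$, and we consider the closed $W$-valued form on $S$
$$\vartheta(a;\varphi,P)=\sum_{x\in V^g}\varphi(x)\,\psi_{P^{a^{-1}}}(xa).$$
By (\ref{exact}), it is cohomologous to
\begin{equation}\label{leading}
\sum_{x\in V^g}\varphi(x)\,e^{-\pi\langle xa,xa\rangle}\,P(x)\,s_{xa}^*\UU .
\end{equation}
The exponential is the value of $q^{T(x)}$ at $\tau=iy$. Moreover
$s_{xa}^*\UU=s_x^*\UU_a$, where $\UU_a$ is the pull-back of $\UU$ by the
complex-linear automorphism of $\NN^g$ induced by $a$. This is again a Thom form.

Let $\eta$ be a linear form on $H^{2c}(S(\CC),W)$; we also write $\eta$ for
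$\eta\circ\cl$. It is given by integration over a compact cycle with coefficients
in $W^\vee$, on which (\ref{leading}) converges absolutely and uniformly. We group
the terms according to $T(x)$ and apply lemma \ref{thom}. This shows that
$\Phi_\eta(iy;\varphi,P)$ converges absolutely, with sum
$\eta(\vartheta(a;\varphi,P))$. As $y$ is arbitrary, $\Phi_\eta$ converges
absolutely on $\hh$.

Finally, the Fourier transform of $x\mapsto f(xa^{-1})$ is
$x\mapsto N_V(y)\widehat f(xa)$. So (\ref{fourier}) and Poisson's formula give
\begin{align*}
\vartheta(a^{-1};\varphi,P)&=(-1)^ci^\kappa N_V(y)\sum_{x\in V^g}
\widehat\varphi(x)\,\psi_{P^a}(xa)\\
&=(-1)^ci^\kappa N_V(y)\,\vartheta(a;\widehat\varphi,P^y),
\end{align*}
because $(P^y)^{a^{-1}}=P^a$. Applying $\eta$ yields (\ref{inversion}). $\square$

\begin{cor}\label{large} Assume that $p_\sigma\geq4c+3$ for all $\sigma$, and that
$W$ is full. Then every linear form on $\HH^{2c}(S,W(c))$ is modular. \end{cor}

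{\it Proof:} By \ref{vanishing} and \ref{inj}, $\cl$ is injective on this space, so
every linear form factors through it. $\square$

\section{Modularity in continuous cohomology}\label{secmain}

\subsection{Raising the weight} \label{raise} Let now $V$ and $W$ be arbitrary. We
take $U=B^t$ with $t=4c+3$, and $V'=V\oplus U$ as in \S\ref{setres}. In orthonormal
coordinates, the $\sigma$-component of $u\in U_\RR^g$ is a matrix over $\KK$ with
$n$ columns and $kt\geq2n$ rows. Let $A_\sigma$ be formed by its first $n$ rows and
$A'_\sigma$ by the next $n$. We put
$$Q(u)=\prod_\sigma\det(A_\sigma+iA'_\sigma)\quad(\KK=\RR),\qquad
Q(u)=\prod_\sigma\det A_\sigma\cdot\overline{\det A'_\sigma}\quad(\KK=\CC).$$
This is a non-zero homogeneous polynomial, say of degree $\kappa_0$. It is
harmonic, being holomorphic in the entries of $A+iA'$, respectively in those of $A$
and $\overline{A'}$. It satisfies $Q^a=\chi(a)Q$, with $\chi(a)=\prod\det a_\sigma$,
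respectively $\prod|\det a_\sigma|^2$. Hence $Q$ is pluriharmonic.

For $\varphi_U\in\Sch(U^g)$, put
$$\theta(\tau;\varphi_U)=\sum_{u\in U^g}\varphi_U(u)\,Q(u)\,q^{T(u)}.$$
These series converge, and Poisson's formula gives the classical identity
\begin{equation}\label{theta}
\theta(iy^{-1};\varphi_U)=i^{\kappa_0}N_U(y)\,\chi(y)\,
\theta(iy;\widehat{\varphi_U}).
\end{equation}
They have no common zero. Indeed, choose $u_0\in U^g$ with $Q(u_0)\neq0$ and a
lattice $\Lambda\subset U^g$, and take for $\varphi_U$ the characteristic function
of the closure of $u_0+j\Lambda$. At any given $\tau$, $\theta(\tau;\varphi_U)$
tends to $Q(u_0)q^{T(u_0)}\neq0$ as $j\rightarrow\infty$.

\begin{lemma}\label{lift} Let $P:\VV\rightarrow W$ be equivariant, pluriharmonic
and homogeneous of degree $\kappa$. There exist a full representation $W'$ of
$G'_\CC$, an equivariant pluriharmonic polynomial $P':\VV'\rightarrow W'$,
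homogeneous of degree $\kappa+\kappa_0$, and a $G$-equivariant linear map
${\rm pr}:W'\rightarrow W$, such that
$${\rm pr}\big(P'(x,u)\big)=Q(u)\,P(x).$$
\end{lemma}

{\it Proof:} For $w^\vee\in W^\vee$, the polynomial
$$R_{w^\vee}(x,u)=w^\vee(P(x))\,Q(u)$$
is pluriharmonic on $\VV'$, since the Laplacian of $\VV'$ is the sum of those of
the two factors. Let $\mathcal R$ be the span of the $G'(\RR)$-translates of all
the $R_{w^\vee}$. It is a finite-dimensional space of pluriharmonic polynomials,
homogeneous of degree $\kappa+\kappa_0$. We take $W'=\mathcal R^\vee$, and let
$P'(x')$ be evaluation at $x'$. As $G$ acts trivially on $U$, the map
$w^\vee\mapsto R_{w^\vee}$ is $G$-equivariant, and we let ${\rm pr}$ be its
transpose. It remains to see that $\mathcal R$ is full.

The representation of $M$ generated by $R_{w^\vee}$ is the twist by $\chi$ of the
one generated by $w^\vee\circ P$. The latter is polynomial in the entries of $a$
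(and of $\overline a$ if $\KK=\CC$). Twisting by $\chi$ adds $(1,\dots,1)$ to each
partition. So, in the decomposition (\ref{KV}) for $V'$, the polynomial
$R_{w^\vee}$ only has components for which $\lambda_n\geq1$ (and $\nu_n\geq1$) at
every $\sigma$. The sum of these components is stable under $G'$, and is a sum of
full representations. It contains $\mathcal R$. $\square$

\begin{thm}\label{main} Let $V$ and $S$ be as in \S\ref{shimura}, let $g\geq1$, and
let $W$ be an algebraic representation of $G_\CC$. Then every linear form $\eta$ on
$\HH^{2c}(S,W(c))$ is modular.

In other words, for every $\varphi\in\Sch(V^g)$ fixed by $K$ and every equivariant
pluriharmonic polynomial $P:\VV\rightarrow W$ which is homogeneous of degree
$\kappa$, the series $\sum_T\eta(Z(T;\varphi,P))\,q^T$ converges absolutely on
$\hh$ and satisfies (\ref{inversion}). \end{thm}

{\it Proof:} Fix $\eta$, $\varphi$ and $P$, and let $W'$, $P'$, ${\rm pr}$ be given
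by lemma \ref{lift}. Let $\varphi_U\in\Sch(U^g)$. Choose a neat compact open
subgroup $K'\subset G'(\AAA_f)$ which fixes $\varphi\otimes\varphi_U$; it also
fixes the Fourier transform $\widehat\varphi\otimes\widehat{\varphi_U}$. Let $S_1$
be the variety attached to $V$ and $K\cap K'$, and $\iota:S_1\rightarrow S'$ the
natural map.

The pull-back from $S$ to $S_1$ is injective (\S\ref{cont}) and respects the
classes $Z$ (\ref{restriction}). So $\eta$ extends to a linear form $\eta_1$ on
$\HH^{2c}(S_1,W(c))$, and $\Phi_{\eta_1}=\Phi_\eta$. Put
$$\eta'=\eta_1\circ{\rm pr}\circ\iota^*:\ \HH^{2c}(S',W'(c))\longrightarrow\CC.$$
Corollary \ref{large} applies to $V'$ and $W'$, so $\eta'$ is modular. We have
${\rm pr}(P'^a(x,u))=\chi(a)Q(u)P^a(x)$ for $a\in M$. Proposition
\ref{restriction} therefore gives, for every $y>0$, the identities of formal series
\begin{align}
\Phi_{\eta'}(\tau;\varphi\otimes\varphi_U,P')&=
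\theta(\tau;\varphi_U)\,\Phi_\eta(\tau;\varphi,P),\label{prod1}\\
\Phi_{\eta'}(\tau;\widehat\varphi\otimes\widehat{\varphi_U},P'^y)&=
\chi(y)\,\theta(\tau;\widehat{\varphi_U})\,
\Phi_\eta(\tau;\widehat\varphi,P^y).\label{prod2}
\end{align}

By (\ref{prod1}), the product $\theta(\tau;\varphi_U)\Phi_\eta(\tau;\varphi,P)$
converges for every $\varphi_U$. Lemma \ref{division} shows that
$\Phi_\eta(\tau;\varphi,P)$ converges. Since $\varphi$ and $P$ were arbitrary, both
(\ref{prod1}) and (\ref{prod2}) are now identities between functions on $\hh$. We
have $N_{V'}=N_VN_U$, so formula (\ref{inversion}) for $\eta'$ reads
\begin{multline*}
\theta(iy^{-1};\varphi_U)\,\Phi_\eta(iy^{-1};\varphi,P)\\
=(-1)^ci^{\kappa+\kappa_0}N_V(y)N_U(y)\,\chi(y)\,\theta(iy;\widehat{\varphi_U})\,
\Phi_\eta(iy;\widehat\varphi,P^y).
\end{multline*}
Given $y$, we choose $\varphi_U$ with $\theta(iy^{-1};\varphi_U)\neq0$ and divide
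by (\ref{theta}). This gives (\ref{inversion}) for $\eta$. $\square$

\section{Consequences, remarks and questions}

\subsection{Arithmetic theta lifts} Fix $\varphi$ and a finite-dimensional
$M$-stable space $R$ of equivariant pluriharmonic polynomials with values in $W$.
Let $\mathcal M$ be the finite-dimensional space of holomorphic $R^\vee$-valued
modular forms having the weight and level described in \S\ref{series}. For
$F\in\mathcal M$, write $a_F(T)\in R^\vee$ for its Fourier coefficients.

\begin{cor}\label{lifts} Let $F_1,\dots,F_s$ be a basis of $\mathcal M$. There are
unique classes $\Theta_1,\dots,\Theta_s\in\HH^{2c}(S,W(c))$ such that
$$Z(T;\varphi,P)=\sum_{j=1}^s a_{F_j}(T)(P)\;\Theta_j\qquad
(T\in\Herm,\ P\in R).$$
In particular, these cycles span a space of dimension at most $\dim\mathcal M$.
\end{cor}

{\it Proof:} The linear forms $F\mapsto a_F(T)(P)$ span $\mathcal M^\vee$. If a
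linear combination of them is zero, the same combination of the $Z(T;\varphi,P)$ is
killed by every $\eta$, by theorem \ref{main}, and so is zero. This defines a
linear map $\mathcal M^\vee\rightarrow\HH^{2c}(S,W(c))$. The $\Theta_j$ are the
images of the dual basis. $\square$ \par\vspace{2 mm}

All these classes are thus defined over a single number field $L$. If
$H^{2c}(S(\CC),W)=0$, the Hochschild--Serre spectral sequence provides the
$\ell$-adic Abel--Jacobi map
$${\rm AJ}:H^{2c}_{\rm cont}(S_L,W(c))\longrightarrow
H^1\big(L,H^{2c-1}(S_{\Qb},W(c))\big).$$
Applying it to the formula of \ref{lifts}, we get:

\begin{cor}\label{AJ} Assume that $H^{2c}(S(\CC),W)=0$. Then the series
$\sum_T{\rm AJ}(Z(T;\varphi,\cdot))\,q^T$ belongs to
$\mathcal M\otimes H^1(L,H^{2c-1}(S_{\Qb},W(c)))$. \end{cor}

{\it Remarks:} i) Let $B\neq\QQ$ be a totally real field, and let $V$ have
signature $(2g-1,2)$ at one place and be positive definite at the others. Then $S$
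is compact of dimension $2g-1$, and $c=g$. By (\ref{KV}), every irreducible $W$ is
the target of a non-zero equivariant pluriharmonic $P$. If $W$ has regular highest
weight, the cohomology is concentrated in degree $2g-1$ (\cite{VZ}), so \ref{AJ}
applies. We obtain a theta lift from Hilbert--Siegel forms of half-integral weight
to Galois cohomology, in every regular weight. For $g=1$ the cycles are Heegner
cycles on a Shimura curve. \par\vspace{1 mm}

ii) Every polynomial on $\VV$ is a sum of products of a polynomial in $T(x)$ and a
pluriharmonic polynomial (\cite{KV}). By complete reducibility, the same holds for
equivariant $W$-valued polynomials. The generating series for an arbitrary
equivariant $P$ is therefore a finite sum of derivatives of components of modular
forms. \par\vspace{1 mm}

iii) For $P=1$, theorem \ref{main} says that Kudla's series in
${\rm CH}^c(S)\otimes\CC$ is modular modulo the kernel of the cycle map to
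$\HH^{2c}(S,\Qb_\ell(c))$. We do not prove that this map is injective on special
cycles.

\subsection{Questions} ${}^{}$\par\vspace{1 mm}

(Q1) When $W$ is cut out of a family of abelian varieties, the classes
$Z(T;\varphi,P)$ come from algebraic cycles on its total space. Do the relations of
\ref{lifts} hold in its Chow group, as they do for modular curves by \cite{Du}?
\par\vspace{2 mm}

(Q2) Proposition \ref{vanishing} says nothing about torsion. For a lattice in $W$,
the relations of \ref{lifts} hold up to a power of $\ell$. How does this power
depend on the weight? \par\vspace{2 mm}

(Q3) In the situation of remark i), are the $\ell$-adic heights of the classes
$\Theta_j$ given by central derivatives of $\ell$-adic $L$-functions?

\end{document}
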